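\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ban}{\mathrm{Ban}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title{Injectivity of the ground field and Kalton's K-space conjecture}
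\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $0<p<1$, the Archimedean Banach field $(\R,|\cdot|^{p})$ is not injective as a Banach module over itself. The Banach spaces against which it remains injective are called K-spaces. We characterise them by means of flows on graphs of bounded degree, and deduce that all $C^{*}$-algebras, the disc algebra, and $H^{\infty}$ are K-spaces. We then disprove Kalton's conjecture that a Banach space is a K-space precisely when its dual has finite cotype. In fact, we construct a K-space whose dual has cotype $2$ and whose bidual is not a K-space, so no local property of the dual can replace cotype in the conjecture. As a further application, every metric space embeds coarsely in a Banach space of finite cotype, and there is a space of cotype $2$ that admits no expanders.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

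Let $R$ be a complete Archimedean valued field. By Ostrowski's Theorem, $R$ is $\R$ or $\mathbb{C}$ with the absolute value $|\cdot|^{p}$ for some $0<p\le1$. When $p=1$, the Hahn-Banach Theorem makes $R$ injective in the category $\Ban_{R}$ of Banach $R$-modules, and injective resolutions are built from this fact. Kelly \cite{Kelly} uses cotorsion theory to construct enough injectives for non-Archimedean modules over non-Archimedean Banach rings, and leaves the Archimedean case open. When $p<1$, the Archimedean difficulty already appears for the ground field. Here $\Ban_{R}$ is the category of $p$-Banach spaces, and $L_{p}[0,1]$ has no non-zero bounded functional.

This article asks how much of the Hahn-Banach Theorem survives. A Banach space $X$ is a \textit{K-space} if bounded functionals extend along every admissible monomorphism of $\Ban_{R}$ with cokernel $X$. In the notation of \cite{Kelly}, this reads $R\in\{X\}^{\perp}$. The condition does not depend on $p<1$. It is equivalent to asking that every quasi-Banach extension of $X$ by a Banach space be locally convex \cite{Kal78}.

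Three classical results govern the subject. Spaces of non-trivial type are K-spaces \cite{Kal78}. Quotients of $\mathcal{L}_{\infty}$-spaces are K-spaces, by the theorem of Kalton and Roberts \cite{KR}. Finally, $\ell_{1}$ is not a K-space, as was shown by Kalton, Ribe, and Roberts (see \cite{Kal78,Ribe}). The last fact is the reason that non-convex spaces enter condensed analytic geometry \cite{Scholze}. It implies that the dual of a K-space has finite cotype, since otherwise the space contains uniformly complemented copies of $\ell_{1}^{n}$. Kalton conjectured the converse; see \cite[\S4]{Kal03} and \cite[Chapter 3]{CC}. To our knowledge, the conjecture had not been decided even for the compact or bounded operators on Hilbert space, or for the disc algebra.

We show that these test spaces are all K-spaces, but that the conjecture is false.

\subsection{Strategies for extending functionals}
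Both conclusions come from one criterion, which involves the metric geometry of the dual.

\subsubsection{Extension by flows}
Kalton and Roberts used sparse graphs, namely concentrators, to treat $\ell_{\infty}$. We show that sparse graphs account for every K-space.

\begin{theorem}[Theorem \ref{thm:criterion}]
A Banach space $X$ is a K-space if and only if there is a constant $C$ with the following property. Whenever $x_{1},\ldots,x_{N}$ lie in the unit ball and sum to zero, there is a finite connected graph of maximal degree at most $3$, with disjoint sets of vertices $V_{1},\ldots,V_{N}$ of a common size $m\ge1$, such that
$$\frac{1}{mN}\sum_{i=1}^{N}\sum_{v\in V_{i}}h_{v}(x_{i})\le C$$
for every $1$-Lipschitz map $v\mapsto h_{v}$ from the graph to $X^{*}$.
\end{theorem}

\subsubsection{Extension by expanders}
The criterion holds as soon as $X^{*}$-valued functions satisfy a Poincar\'e inequality on some sequence of expanders. For duals of $C^{*}$-algebras, such an inequality comes from the Mazur map argument of Matou\v{s}ek and Ozawa \cite{Mat,Oza}. For $L_{1}/H^{1}_{0}$ we prove one using analytic partitions of unity, in the manner of Bourgain and Kislyakov \cite{Bou,Kis}.

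\begin{theorem}[Theorem \ref{thm:positive}]
Every $C^{*}$-algebra is a K-space. So are the disc algebra, $H^{\infty}$, and all Banach space quotients of these algebras.
\end{theorem}

\subsubsection{Obstructions by slow variation}
To violate the criterion, we need a dual space in which every sparse graph can be spread out. Spaces of Lipschitz functions provide this, but their duals need not have finite cotype. We show that cotype appears once the metric is composed with a sufficiently concave function.

\begin{theorem}[Theorems \ref{thm:main} and \ref{thm:reflexive}]\leavevmode
\begin{enumerate}
\item There is a separable K-space $X$ such that $X^{***}$ has cotype $2$ and $X^{**}$ is not a K-space.
\item There is a separable Banach space that is not a K-space, and whose dual has cotype $2$.
\item For each $q>2$ there is a separable reflexive Banach space that is not a K-space, and whose dual has cotype $q$.
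\end{enumerate}
\end{theorem}

By local reflexivity, $X^{*}$ and $X^{***}$ are finitely representable in one another. Thus (1) also rules out every variant of the conjecture in which cotype is replaced by another local property of the dual.

The cotype estimates have consequences outside homological algebra. Mendel and Naor \cite{MN08} proved that cotype obstructs coarse embeddings into spaces of non-trivial type, and Lafforgue \cite{Laf} constructed expanders relative to all such spaces. It has been asked whether these results extend to spaces of finite cotype (see \cite{MN08,MN14}). Corollary \ref{cor:coarse} shows that neither does.

\subsection{Structure}
Section \ref{sec:flows} recalls the description of extensions by quasi-linear functionals and proves the criterion. Section \ref{sec:slow} contains the main technical work. There we introduce spaces of slowly varying functions, estimate the cotype of their duals, and show that over finite graphs they are K-spaces with a uniform constant. In Section \ref{sec:apps} we deduce the positive results, the counterexamples, and the statements on coarse embeddings.

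\section{K-spaces and flows}\label{sec:flows}

Fix $0<p<1$, and put $R=(\R,|\cdot|^{p})$. Banach spaces are real, and complex ones are regarded as real by restricting scalars. We write $B_{X}$ for the closed unit ball of $X$, and $\avg$ for the uniform average over a finite set.

\subsection{Quasi-linear functionals}
A Banach space $X$ becomes an object of $\Ban_{R}$ when it is given the norm $\|\cdot\|^{p}$.

\begin{definition}
A Banach space $X$ is a \textit{K-space} if, whenever $A$ is a closed submodule of a Banach $R$-module $B$ with $B/A\cong X$, every bounded morphism $A\to R$ extends to $B$.
\end{definition}

By taking pushouts, this is the same as asking that every exact sequence $0\to R\to B\to X\to0$ in $\Ban_{R}$ splits.

\begin{definition}
A function $f:X\to\R$ is \textit{quasi-linear} if $f(tx)=tf(x)$ for all $t\in\R$, and there is a constant $Q$ with
$$|f(x+y)-f(x)-f(y)|\le Q(\|x\|+\|y\|)\qquad(x,y\in X).$$
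The least such constant is denoted $Q(f)$. A \textit{null family} is a finite family $\mathbf{x}=(x_{1},\ldots,x_{N})$ in $B_{X}$ with sum zero. We put
$$Z(f)=\sup_{\mathbf{x}\text{ null}}\Big|\avg_{i}f(x_{i})\Big|,\qquad\kappa(X)=\sup\{Z(f):Q(f)\le1\}.$$
\end{definition}

Two estimates will be used repeatedly. Induction gives
\begin{equation}\label{eq:sum}
\Big|f\Big(\sum_{i=1}^{n}x_{i}\Big)-\sum_{i=1}^{n}f(x_{i})\Big|\le nQ(f)\sum_{i=1}^{n}\|x_{i}\|.
\end{equation}
Moreover,
\begin{equation}\label{eq:Z}
\Big|\sum_{i}f(x_{i})\Big|\le Z(f)\sum_{i}\|x_{i}\|\qquad\text{whenever }\sum_{i}x_{i}=0.
\end{equation}
To see this, replace each $x_{i}\ne0$ by $n_{i}=\lceil m\|x_{i}\|\rceil$ copies of $mx_{i}/n_{i}$, and let $m\to\infty$.

\begin{proposition}[\cite{Kal78}]\label{prop:kalton}
A Banach space $X$ is a K-space if and only if $\kappa(X)<\infty$.
\end{proposition}

\begin{proof}
We use two results of \cite{Kal78}, for which see also \cite{CC}. First, every quasi-Banach extension of $X$ by $\R$ has an equivalent $p$-norm. Second, all such extensions split if and only if there is $C$ such that each quasi-linear $f$ admits a linear, possibly discontinuous, functional $\ell$ with $|f-\ell|\le CQ(f)\|\cdot\|$.

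It remains to compare the second condition with $Z(f)$. If $|f-\ell|\le c\|\cdot\|$, then clearly $Z(f)\le c$. Conversely, suppose that $Z(f)<\infty$. The function
$$x\mapsto\inf\Big\{\sum_{i}\big(f(x_{i})+Z(f)\|x_{i}\|\big):\sum_{i}x_{i}=x\Big\}$$
is finite by \eqref{eq:Z}, and is sublinear. Any linear $\ell$ below it satisfies $|f-\ell|\le Z(f)\|\cdot\|$.
\end{proof}

If $X$ is finite-dimensional, then $Z(f)$ is always finite. Indeed, subtract the linear functional agreeing with $f$ on a basis, and apply \eqref{eq:sum}.

\begin{remark}
Our results transfer to $(\mathbb{C},|\cdot|^{p})$. A complex functional extends whenever its real part does, and the complexification of a non-split real extension does not split.
\end{remark}

\subsection{The flow criterion}
Graphs are simple and carry the path metric. A graph is \textit{subcubic} if all its degrees are at most $3$. If all degrees are at most $D$, then at most $(D+1)^{t}$ vertices lie at distance less than $t$ from a given vertex.

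\begin{definition}
An \textit{$N$-labelled graph} is a finite connected graph $\Gamma=(V,E)$ together with disjoint subsets $V_{1},\ldots,V_{N}\subset V$ of a common size $m\ge1$. For a null family $\mathbf{x}=(x_{1},\ldots,x_{N})$, put
$$\cost(\mathbf{x},\Gamma)=\sup\Big\{\frac{1}{mN}\sum_{i}\sum_{v\in V_{i}}h_{v}(x_{i})\;:\;h:V\to X^{*}\text{ is $1$-Lipschitz}\Big\}.$$
Define $\gamma_{d}(X)=\sup_{\mathbf{x}}\inf_{\Gamma}\cost(\mathbf{x},\Gamma)$, where $\Gamma$ runs over the labelled graphs with degrees at most $d$.
\end{definition}

Orient the edges of $\Gamma$ arbitrarily. For $y:E\to X$, let $\partial y(v)$ be the sum of $y$ over the edges entering $v$, minus its sum over the edges leaving $v$. We call $y$ a \textit{flow for} $\mathbf{x}$ if $\partial y=x_{i}$ on $V_{i}$ for each $i$, and $\partial y=0$ at the remaining vertices. The following is a vector-valued form of Kantorovich-Rubinstein duality.

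\begin{lemma}\label{lem:duality}
The number $\cost(\mathbf{x},\Gamma)$ is the infimum of $\frac{1}{mN}\sum_{e}\|y_{e}\|$ over all flows $y$ for $\mathbf{x}$.
\end{lemma}

\begin{proof}
A flow $y$ exists, since $\Gamma$ is connected and the prescribed values sum to zero. The distance from $y$ to $\ker\partial$ in $\ell_{1}(E;X)$ is the supremum of $\sum_{e}k_{e}(y_{e})$ over those $k$ in the unit ball of $\ell_{\infty}(E;X^{*})$ that annihilate $\ker\partial$. These $k$ are the ones whose signed sum around each cycle vanishes, that is, the gradients of $1$-Lipschitz maps $h$. For such a gradient, $\sum_{e}k_{e}(y_{e})=\sum_{v}h_{v}(\partial y(v))$.
\end{proof}

\begin{theorem}\label{thm:criterion}
For every Banach space $X$ and every $d\ge3$,
$$\kappa(X)\le2d\,\gamma_{d}(X)\qquad\text{and}\qquad\gamma_{3}(X)\le6\kappa(X)+13.$$
In particular, $X$ is a K-space if and only if $\gamma_{3}(X)<\infty$.
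\end{theorem}

\begin{proof}
Let $Q(f)\le1$, and let $y$ be a flow for $\mathbf{x}$ on a graph with degrees at most $d$. Apply \eqref{eq:sum} to $\partial y(v)$, and sum over $v$. Each $f(y_{e})$ occurs twice, with opposite signs, so
$$m\Big|\sum_{i}f(x_{i})\Big|\le2d\sum_{e}\|y_{e}\|.$$
Lemma \ref{lem:duality} now gives the first inequality.

For the second, suppose that $\kappa=\kappa(X)$ is finite, and fix a null family $\mathbf{x}$. Let $W$ be the algebraic direct sum of all the one-dimensional subspaces of $X$. Write $[x]\in W$ for $x$ regarded as an element of its own line, with $[0]=0$. Let $W_{0}$ be the kernel of the summation map $W\to X$. By telescoping, each $w\in W_{0}$ is a finite sum
$$w=\sum_{j}\big([a_{j}]+[b_{j}]+[c_{j}]\big),\qquad a_{j}+b_{j}+c_{j}=0.$$
The infimum of $\sum_{j}(\|a_{j}\|+\|b_{j}\|)$ over these representations is a seminorm $|w|$ on $W_{0}$.

Take $w=\sum_{i}[x_{i}]$. There is a linear functional $F$ on $W$ that is dominated by $|\cdot|$ on $W_{0}$ and has $F(w)=|w|$. The function $f(x)=F([x])$ is quasi-linear with $Q(f)\le1$, so $|w|\le\kappa N$. Choose a representation of $w$ by non-zero triples with $\sum_{j}(\|a_{j}\|+\|b_{j}\|)\le(\kappa+1)N$, and let $m$ exceed the number of triples. Replace the $j$th triple by $n_{j}=\lceil m(\|a_{j}\|+\|b_{j}\|)\rceil$ copies of its multiple by $m/n_{j}$. After renaming, we obtain
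\begin{equation}\label{eq:triples}
m\sum_{i}[x_{i}]=\sum_{j=1}^{k}\big([a_{j}]+[b_{j}]+[c_{j}]\big),\qquad k\le(\kappa+2)mN,
\end{equation}
where each triple sums to zero and all vectors lie in $B_{X}$.

List $m$ copies of each $x_{i}$, together with all the vectors $-a_{j},-b_{j},-c_{j}$. By \eqref{eq:triples}, the entries on any one line sum to zero. The list can therefore be ordered as $u_{1},\ldots,u_{n}$ with all partial sums in $B_{X}$. To do so, treat one line at a time, and follow each non-zero partial sum by an entry of the opposite sign.

Form a path on $1,\ldots,n$, and let the edge from $l+1$ to $l$ carry $u_{1}+\cdots+u_{l}$. The boundary at $l$ is then $u_{l}$. For each $j$, add a new vertex, with edges carrying $a_{j},b_{j},c_{j}$ to the positions of $-a_{j},-b_{j},-c_{j}$. Let $V_{i}$ consist of the positions of the $m$ copies of $x_{i}$. The result is a subcubic labelled graph, with a $B_{X}$-valued flow for $\mathbf{x}$. It has fewer than $mN+6k\le(6\kappa+13)mN$ edges.
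\end{proof}

\subsection{Expanders}
In many cases the graph can be chosen without looking at the vectors.

\begin{definition}[cf. \cite{MN14}]
A Banach space $Y$ \textit{admits expanders} if there are $d\ge3$, $C>0$, and arbitrarily large finite connected $d$-regular graphs on which every $Y$-valued function $h$ satisfies
\begin{equation}\label{eq:poincare}
\avg_{v}\|h_{v}-\bar{h}\|\le C\avg_{u\sim v}\|h_{u}-h_{v}\|.
\end{equation}
Here $\bar{h}=\avg_{v}h_{v}$, and the second average is over ordered pairs of adjacent vertices.
\end{definition}

For fixed graphs and fixed $C$, the inequality passes to subspaces and to $\ell_{1}$-sums. By local reflexivity it also passes to biduals.

\begin{corollary}\label{cor:expanders}
If $X^{*}$ admits expanders, then every quotient of $X$ is a K-space.
\end{corollary}

\begin{proof}
The dual of a quotient is a subspace of $X^{*}$, so it suffices to treat $X$. Given a null family of length $N$, take one of the graphs with $|V|\ge N$. Choose any disjoint sets $V_{i}$ of size $m=\lfloor|V|/N\rfloor$, so that $|V|\le2mN$. Subtracting $\bar{h}$ from $h$ does not alter the sum defining the cost. Hence \eqref{eq:poincare} bounds the cost by $2C$, and Theorem \ref{thm:criterion} applies.
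\end{proof}

\section{Spaces of slowly varying functions}\label{sec:slow}

Let $M$ be a metric space, in which we allow infinite distances. Let $\omega$ be an increasing concave function on $[0,\infty)$ with $\omega(0)=0$. Consider the functions $\varphi:M\to\R$ for which
$$\|\varphi\|=\sup_{0<\dist(u,v)<\infty}\frac{|\varphi(u)-\varphi(v)|}{\omega(\dist(u,v))}$$
is finite. Modulo the functions of seminorm zero, they form a Banach space. We need two cases.

\begin{definition}
For $\omega(t)=t^{\alpha}$ with $0<\alpha<1$, this space is denoted $\Lip_{\alpha}(M)$. When $M$ is a graph and $\omega(t)=\log_{2}(1+t)$, it is denoted $\Lambda(M)$.
\end{definition}

For points at finite distance, the functional $\delta_{u}-\delta_{v}:\varphi\mapsto\varphi(u)-\varphi(v)$ has norm $\omega(\dist(u,v))$. Series of functions are summed in the sense of these increments. We write $\Lip(\varphi)$ for the ordinary Lipschitz constant, which on a graph can be computed on edges.

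\subsection{Decomposition into scales}
We use the standard regularisation by infimal convolution (compare \cite{Kal04}). For $\|\varphi\|\le1$ and $t>0$, put
$$\varphi^{t}(u)=\inf_{v}\Big(\varphi(v)+\frac{\omega(t)}{t}\dist(u,v)\Big).$$
Since $\omega(s)\le\omega(t)\max\{1,s/t\}$, we have
\begin{equation}\label{eq:infconv}
\varphi-\omega(t)\le\varphi^{t}\le\varphi,\qquad\Lip(\varphi^{t})\le\omega(t)/t.
\end{equation}

From now on $\omega(t)$ always denotes $\log_{2}(1+t)$. The scales suited to this function are $r_{0}=1$ and $r_{s}=2^{2^{s-1}}$ for $s\ge1$. In the next lemma, decomposition gives Lipschitz constants $r_{s}^{-2}$, whereas reassembly only requires $r_{s}^{-1}$. Both of our results on $\Lambda(M)$ depend on this gap.

\begin{lemma}\label{lem:scales}
Let $M$ be a graph.
\begin{enumerate}
\item Each $\varphi\in B_{\Lambda(M)}$ can be written as $8\sum_{s\ge0}2^{s}\psi_{s}$, with $|\psi_{s}|\le1$ and $\Lip(\psi_{s})\le r_{s}^{-2}$. If $M$ is finite, the sum can be taken to be finite.
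\item Let $L\ge1$. If $|g_{s}|\le1$ and $\Lip(g_{s})\le L/r_{s}$ for all $s\ge0$, then $\sum_{s}2^{s}g_{s}$ defines an element of $\Lambda(M)$ of norm at most $64\,\omega(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\varphi_{s}=\varphi^{t}$ with $t=r_{s}^{2}$. Then $\varphi_{0}=\varphi$, since $\varphi$ is $1$-Lipschitz. By \eqref{eq:infconv},
$$|\varphi-\varphi_{s}|\le2^{s+1},\qquad\Lip(\varphi_{s})\le2^{s+1}r_{s}^{-2}.$$
If $M$ is finite, these bounds remain true after replacing $\varphi_{s}$ by $0$ for all large $s$. Take $\psi_{s}=2^{-s-3}(\varphi_{s}-\varphi_{s+1})$. The series telescopes to $\varphi$ because $\Lip(\varphi_{s})\to0$.

(2) Let $\dist(u,v)=n\ge1$, and put $\tau=Ln$. Then $|g_{s}(u)-g_{s}(v)|\le2\min\{1,\tau/r_{s}\}$. Let $S$ be the largest index with $r_{S}\le\tau$, so that $2^{S}\le2\omega(\tau)$. For $i\ge0$ we have $\tau/r_{S+1+i}\le r_{S+1}^{1-2^{i}}\le2^{1-2^{i}}$. Hence
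$$\sum_{s}2^{s}\min\{1,\tau/r_{s}\}\le2^{S+1}+2^{S+1}\sum_{i\ge0}2^{i+1-2^{i}}\le8\cdot2^{S}\le16\,\omega(\tau).$$
To finish, note that $\omega(Ln)\le\omega(L)+\omega(n)\le2\omega(L)\omega(n)$.
\end{proof}

\subsection{Cotype of the dual}
Let $\eps=(\eps_{1},\ldots,\eps_{k})$ be uniformly distributed on $\{\pm1\}^{k}$. A Banach space has \textit{cotype} $q$ if there is $C$ such that
$$\Big(\sum_{i}\|\mu_{i}\|^{q}\Big)^{1/q}\le C\,\E\Big\|\sum_{i}\eps_{i}\mu_{i}\Big\|$$
for all finite families $(\mu_{i})$. We estimate the cotype of $X^{*}$ through the following observation. If $g_{\eps}\in X$ and $\E\,\eps_{i}g_{\eps}=x_{i}$ for all $i$, then for $\mu_{i}\in X^{*}$,
\begin{equation}\label{eq:lift}
\sum_{i}\mu_{i}(x_{i})=\E\Big(\sum_{i}\eps_{i}\mu_{i}\Big)(g_{\eps})\le\max_{\eps}\|g_{\eps}\|\cdot\E\Big\|\sum_{i}\eps_{i}\mu_{i}\Big\|.
\end{equation}

\subsubsection{Riesz products}
The elements $g_{\eps}$ will be made from the classical complex Riesz products
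$$P_{\eps}(z)=\operatorname{Im}\prod_{j=1}^{k}(1+\mathrm{i}\eps_{j}z_{j}),\qquad z\in\R^{k}.$$
We write $|z|$ for the Euclidean norm.

\begin{lemma}\label{lem:riesz}
Let $|z|,|z'|\le1$.
\begin{enumerate}
\item We have $|P_{\eps}(z)|\le2$, and $\E\,\eps_{j}P_{\eps}(z)=z_{j}$ for each $j$.
\item We have $|P_{\eps}(z)-P_{\eps}(z')|\le2\sum_{j}|z_{j}-z_{j}'|$.
\item If $r\ge1$ and $|z-z'|\le r^{-2}$, then $\Prob\big(|P_{\eps}(z)-P_{\eps}(z')|>4/r\big)\le2e^{-r^{2}/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The product has modulus $\rho(z)=\prod_{j}(1+z_{j}^{2})^{1/2}\le e^{1/2}$, and its partial derivatives obey the same bound. Together with the expansion of the product, this proves (1) and (2). For (3), write $P_{\eps}(z)=\rho(z)\sin(\sum_{j}\eps_{j}\arctan z_{j})$. On the unit ball, $|\nabla\rho|\le2$. Therefore
$$|P_{\eps}(z)-P_{\eps}(z')|\le2r^{-2}+2\Big|\sum_{j}\eps_{j}(\arctan z_{j}-\arctan z_{j}')\Big|.$$
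The coefficients in the last sum have Euclidean norm at most $r^{-2}$. By Hoeffding's inequality, the sum exceeds $1/r$ in modulus with probability at most $2e^{-r^{2}/2}$.
\end{proof}

\subsubsection{The H\"older case}

\begin{theorem}\label{thm:holder}
Let $0<\alpha<1$ and $q>2/(1-\alpha)$. For every metric space $M$, the space $\Lip_{\alpha}(M)^{*}$ has cotype $q$, with a constant depending only on $\alpha$ and $q$.
\end{theorem}

\begin{proof}
Let $\varphi_{1},\ldots,\varphi_{k}$ lie in the unit ball of $\Lip_{\alpha}(M)$. For $s\in\mathbb{Z}$, put
$$\psi_{i,s}=2^{-s\alpha-1}\big(\varphi_{i}^{2^{s}}-\varphi_{i}^{2^{s+1}}\big),$$
using the regularisation for the function $t^{\alpha}$. By \eqref{eq:infconv}, we have $|\psi_{i,s}|\le1$, $\Lip(\psi_{i,s})\le2^{-s}$, and $\varphi_{i}=\sum_{s}2^{s\alpha+1}\psi_{i,s}$. Define
$$g_{\eps}=\sum_{s\in\mathbb{Z}}2^{s\alpha+1}\sqrt{k}\,P_{\eps}\big(k^{-1/2}(\psi_{1,s},\ldots,\psi_{k,s})\big).$$
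If $\dist(u,v)=t$, then Lemma \ref{lem:riesz} (1) and (2) give
$$|g_{\eps}(u)-g_{\eps}(v)|\le8\sqrt{k}\sum_{s\in\mathbb{Z}}2^{s\alpha}\min\{1,2^{-s}\sqrt{k}\,t\}\le C_{\alpha}k^{(1+\alpha)/2}t^{\alpha}.$$
Moreover $\E\,\eps_{i}g_{\eps}=\varphi_{i}$. Taking the supremum over the $\varphi_{i}$ in \eqref{eq:lift}, we find
$$\sum_{i\le k}\|\mu_{i}\|\le C_{\alpha}k^{(1+\alpha)/2}\,\E\Big\|\sum_{i\le k}\eps_{i}\mu_{i}\Big\|.$$
Now arrange a family $\mu_{1},\ldots,\mu_{n}$ in order of decreasing norm. By Jensen's inequality, for each $k\le n$,
$$\|\mu_{k}\|\le C_{\alpha}k^{-(1-\alpha)/2}\,\E\Big\|\sum_{i\le n}\eps_{i}\mu_{i}\Big\|.$$
Raising to the power $q$ and summing over $k$ proves the claim.
\end{proof}

\subsubsection{The logarithmic case}
To reach cotype $2$, we must avoid all dependence on $k$. On a graph of bounded degree, we can do this by cutting off the Riesz product near the rare edges where it varies quickly.

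\begin{lemma}\label{lem:onescale}
For each $D$ there is a constant $C_{D}$ with the following property. Let $M$ be a graph with degrees at most $D$, let $r\ge1$, and let $\Phi:M\to\R^{k}$ satisfy $|\Phi|\le1$ and $\Lip(\Phi)\le r^{-2}$. Then there are functions $g_{\eps}:M\to\R$ with
$$\E\,\eps_{i}g_{\eps}=\Phi_{i},\qquad|g_{\eps}|\le C_{D},\qquad\Lip(g_{\eps})\le C_{D}/r.$$
\end{lemma}

\begin{proof}
Call an edge $uv$ \textit{bad for} $\eps$ if $|P_{\eps}(\Phi(u))-P_{\eps}(\Phi(v))|>4/r$. Let $B_{\eps}$ be the set of endpoints of bad edges, and put
$$\chi_{\eps}=\min\{1,\dist(\cdot,B_{\eps})/r\},\qquad g_{\eps}'=\chi_{\eps}P_{\eps}(\Phi).$$
The function $g_{\eps}'$ vanishes at both ends of a bad edge, and changes by at most $6/r$ along any other edge. Also $|g_{\eps}'|\le2$.

By Lemma \ref{lem:riesz} (3), each vertex $u$ satisfies
$$\Prob(\chi_{\eps}(u)\ne1)\le\eta,\qquad\text{where }\eta=2(D+1)^{r+1}e^{-r^{2}/2}.$$
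Define $\Psi:M\to\R^{k}$ by $\Psi_{i}=\Phi_{i}-\E\,\eps_{i}g_{\eps}'=\E\,\eps_{i}(1-\chi_{\eps})P_{\eps}(\Phi)$. Bessel's inequality gives $|\Psi|\le\beta$, where $\beta=2\sqrt{\eta}$. The product $r\beta$ is bounded in terms of $D$ alone. Hence
$$g_{\eps}=g_{\eps}'+\beta P_{\eps}(\Psi/\beta)$$
has the required properties, since the added term is bounded by $2\beta$ and so changes by at most $4\beta$ along an edge.
\end{proof}

\begin{theorem}\label{thm:cotypetwo}
Let $M$ be a graph with degrees at most $D$. For $\varphi_{1},\ldots,\varphi_{k}\in B_{\Lambda(M)}$ and $a\in\R^{k}$ with $|a|\le1$, there are $g_{\eps}\in\Lambda(M)$ with
$$\E\,\eps_{i}g_{\eps}=a_{i}\varphi_{i},\qquad\|g_{\eps}\|\le512\,C_{D}.$$
Consequently, $\Lambda(M)^{*}$ has cotype $2$.
\end{theorem}

\begin{proof}
Write $\varphi_{i}=8\sum_{s}2^{s}\psi_{i,s}$ as in Lemma \ref{lem:scales} (1). Apply Lemma \ref{lem:onescale} to $\Phi=(a_{i}\psi_{i,s})_{i}$ and $r=r_{s}$, obtaining functions $g_{s,\eps}$. By Lemma \ref{lem:scales} (2) with $L=1$, we may take $g_{\eps}=8\sum_{s}2^{s}g_{s,\eps}$. For the last claim, take the supremum over $a$ and the $\varphi_{i}$ in \eqref{eq:lift}.
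\end{proof}

\subsection{Finite graphs}
Here we bound $\kappa(\Lambda(M))$ uniformly over finite subcubic graphs $M$. We place random averages of a null family on the edges of an auxiliary graph $G$. Each average is then shared between the two ends of its edge, in such a way that every vertex receives little. The shares must vary slowly over $M$.

\subsubsection{Sharing between endpoints}
We use a Lipschitz version of the peeling and witness tree arguments familiar from randomised load balancing.

\begin{lemma}\label{lem:sharing}
Let $0<\theta<1$, $r\ge1$, and $J\in\mathbb{N}$. Let $M$ be a finite subcubic graph, and $G$ a finite $d$-regular graph of girth greater than $2J+2$. For the edges $e$ of $G$, let $b_{e}:M\to[-1,1]$ be independent random functions such that
$$\Lip(b_{e})\le r^{-2},\qquad\Prob(|b_{e}(w)|>\theta)\le4^{-4}d^{-2}\quad(w\in M).$$
Then there are random functions $\sigma_{e,v}:M\to[0,1]$, indexed by the edges $e$ and their endpoints $v$, such that
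\begin{enumerate}
\item $\sigma_{e,u}+\sigma_{e,v}=1$ for each edge $e=uv$,
\item $\Lip(\sigma_{e,v})\le15/(\theta r)$, and
\item for each vertex $v$, with probability at least $1-d|M|4^{-2^{J}}$, we have
$$\sum_{e\ni v}\sigma_{e,v}|b_{e}|\le2+2\theta d\quad\text{everywhere on }M.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=\theta r/3$ and $t_{j}=2^{j/2}t$.

\textit{The construction.} Call $e$ \textit{$0$-live at} $w\in M$ if $|b_{e}(w)|>2\theta$. For $1\le j\le J$, we proceed inductively. Let $B_{j,v}\subset M$ be the set of points at which at least three edges containing $v$ are $(j-1)$-live, and put
$$\chi_{j,v}=\max\{0,1-\dist(\cdot,B_{j,v})/t_{j}\}.$$
Call $e=uv$ \textit{$j$-live at} $w$ if it is $(j-1)$-live at $w$ and $\chi_{j,u}(w)\chi_{j,v}(w)>0$.

Fix an order $u,v$ on the endpoints of $e$, and write
$$(c_{1},\ldots,c_{2J})=(\chi_{1,u},\chi_{1,v},\ldots,\chi_{J,u},\chi_{J,v}).$$
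Give the amount $c_{1}\cdots c_{l-1}(1-c_{l})$ to $u$ when $l$ is odd, and to $v$ when $l$ is even. Give the remainder $c_{1}\cdots c_{2J}$ to $u$. Let $\sigma_{e,u}$ and $\sigma_{e,v}$ be the totals. Then (1) holds. Each total is affine in each $c_{l}$ separately, and takes values in $[0,1]$ on $[0,1]^{2J}$. Its Lipschitz constant is therefore at most $\sum_{l}\Lip(c_{l})\le2\sum_{j\ge1}t_{j}^{-1}\le5/t$. This proves (2).

\textit{The amount received.} Fix any vertex $v$ and any $w\in M$, and suppose that no edge containing $v$ is $J$-live at $w$. Let $e\ni v$ be $0$-live at $w$, with $\sigma_{e,v}(w)>0$. The remainder for $e$ vanishes at $w$. So there is $j$ such that $\chi_{j,v}(w)<1$ and $e$ is $(j-1)$-live at $w$. Let $j_{*}$ be the least index with $\chi_{j_{*},v}(w)<1$. It does not depend on $e$, and $e$ is $(j_{*}-1)$-live at $w$. Since $w\notin B_{j_{*},v}$, there are at most two such edges $e$. Every other edge contributes at most $2\theta$ to the sum in (3). It thus suffices to show that
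\begin{equation}\label{eq:live}
\Prob(e\text{ is $J$-live at }w)\le4^{-2^{J}}
\end{equation}
for all $e$ and $w$.

\textit{The probability of survival.} A \textit{successor} of an oriented edge $(u,v)$ is an oriented edge $(v,u')$ with $u'\ne u$. For oriented $e$, define events by $A_{0}(e,w)=\{|b_{e}(w)|>2\theta\}$ and
$$A_{j}(e,w)=\bigcup_{\dist(w,w')<t_{j}}\;\bigcup_{e_{1}\ne e_{2}}A_{j-1}(e_{1},w')\cap A_{j-1}(e_{2},w'),$$
where $e_{1}$ and $e_{2}$ run over the successors of $e$. By induction, if $e$ is $j$-live at $w$, then $A_{j}(e,w)$ occurs for both orientations of $e$. The girth assumption ensures that the two events in each intersection depend on disjoint sets of edges. Hence the numbers $q_{j}=d^{2}\max_{e,w}\Prob(A_{j}(e,w))$ satisfy
\begin{equation}\label{eq:recursion}
q_{j}\le4^{t_{j}}q_{j-1}^{2}\qquad(1\le j\le J).
\end{equation}

For small $j$ the factor $4^{t_{j}}$ is too large, and we use the slow variation of $b_{e}$ instead. Let $j_{0}\ge0$ be least with $2^{j_{0}/2}\ge t$. Summing geometric series gives
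$$\sum_{1\le j\le j_{0}}t_{j}\le5t^{2}\le\theta r^{2},\qquad\sum_{j>j_{0}}2^{-j}t_{j}\le3.$$
Let $j\le\min\{j_{0},J\}$. All points of $M$ involved in $A_{j}(e,w)$ lie within $\theta r^{2}$ of $w$, and over that distance each $b_{e'}$ changes by at most $\theta$. So $A_{j}(e,w)$ is contained in the event defined by the same recursion with $w'=w$ throughout, and with threshold $\theta$ in place of $2\theta$. For these larger events, \eqref{eq:recursion} holds without the factor $4^{t_{j}}$. It follows that $q_{j}\le(4^{-4})^{2^{j}}$. This proves \eqref{eq:live} if $J\le j_{0}$. If $J>j_{0}$, then \eqref{eq:recursion} gives
$$2^{-J}\log_{4}q_{J}\le-4+\sum_{j>j_{0}}2^{-j}t_{j}\le-1,$$
and \eqref{eq:live} follows again.
\end{proof}

\subsubsection{The uniform bound}

\begin{theorem}\label{thm:finite}
There is an absolute constant $\kappa_{0}$ such that $\kappa(\Lambda(M))\le\kappa_{0}$ for every finite subcubic graph $M$, connected or not.
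\end{theorem}

\begin{proof}
First we fix some absolute constants. Choose $0<\theta<1/3$ with $2^{12}\theta\,\omega(4\theta^{-2})\le1/8$. Choose integers $d\ge1/\theta$ and $n\ge4^{4}d^{2}\theta^{-2}$, and put $C=2^{10}\omega(16/\theta)$.

Let $f$ be quasi-linear on $\Lambda(M)$ with $Q(f)\le1$. Since $\Lambda(M)$ is finite-dimensional, $Z(f)<\infty$. Let $x_{1},\ldots,x_{N}$ be a null family. Decompose each $x_{i}$ by Lemma \ref{lem:scales} (1). At each scale, subtract the average over $i$ and divide by $2$. As the $x_{i}$ sum to zero, this gives
$$x_{i}=16\sum_{s=0}^{S}2^{s}\psi_{i,s},\qquad|\psi_{i,s}|\le1,\qquad\Lip(\psi_{i,s})\le r_{s}^{-2},\qquad\sum_{i}\psi_{i,s}=0.$$
Choose $J$ with $C(S+1)d|M|4^{-2^{J}}\le1/8$. Finite $d$-regular graphs of arbitrarily large girth exist \cite{ES}; let $G$ be one of girth greater than $2J+2$.

For each edge $e$ of $G$, draw $n$ indices uniformly from $\{1,\ldots,N\}$, all draws being independent. Let $b_{e}$ be the average of the corresponding $x_{i}$, and $b_{e,s}$ the average of the corresponding $\psi_{i,s}$. By Chebyshev's inequality,
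$$\Prob(|b_{e,s}(w)|>\theta)\le\frac{1}{n\theta^{2}}\le4^{-4}d^{-2}.$$
For each $s$, Lemma \ref{lem:sharing} with $r=r_{s}$ thus provides functions $\sigma^{s}_{e,v}$. Put
$$y_{e,v}=16\sum_{s=0}^{S}2^{s}\sigma^{s}_{e,v}b_{e,s},\qquad z_{v}=\frac{1}{d}\sum_{e\ni v}y_{e,v}.$$
Then $b_{e}=y_{e,u}+y_{e,v}$ for $e=uv$.

Each product $\sigma^{s}_{e,v}b_{e,s}$ is bounded by $1$, and has Lipschitz constant at most $16/(\theta r_{s})$. By Lemma \ref{lem:scales} (2), we always have $\|y_{e,v}\|\le C$, and hence $\|z_{v}\|\le C$. Fix $v$. Outside an event of probability at most $1/(8C)$, the functions $d^{-1}\sum_{e\ni v}\sigma^{s}_{e,v}b_{e,s}$ are bounded by $2/d+2\theta\le4\theta$ for all $s$. Dividing them by $4\theta$ and applying Lemma \ref{lem:scales} (2) with $L=4\theta^{-2}$, we then get
$$\|z_{v}\|\le2^{12}\theta\,\omega(4\theta^{-2})\le1/8.$$
Consequently, $\E\|z_{v}\|\le1/4$.

The vectors $z_{v}$, taken over all vertices and all outcomes of the draws, form a finite family. Its average is $\frac12\E\avg_{e}b_{e}=0$. By \eqref{eq:Z},
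$$\Big|\E\avg_{v}f(z_{v})\Big|\le Z(f)/4.$$
On the other hand, quasi-linearity and \eqref{eq:sum} give
\begin{gather*}
\Big|\avg_{i}f(x_{i})-\E f(b_{e})\Big|\le n,\qquad|f(b_{e})-f(y_{e,u})-f(y_{e,v})|\le2C,\\
\Big|f(z_{v})-\frac1d\sum_{e\ni v}f(y_{e,v})\Big|\le dC.
\end{gather*}
Averaging and combining these estimates, we obtain
$$\Big|\avg_{i}f(x_{i})\Big|\le n+2C+2dC+Z(f)/2.$$
The null family was arbitrary and $Z(f)$ is finite, so $Z(f)\le2(n+2C+2dC)$.
\end{proof}

\section{Injectivity and its failure in \texorpdfstring{$\Ban_{R}$}{Ban R}}\label{sec:apps}

We now apply the criterion, beginning with the positive results.

\subsection{The classical algebras}
Put $\lambda=1/144$. On a regular graph, let $T$ be the operator that averages a function over neighbours. By \cite{LPS}, for some $d$ there are arbitrarily large connected $d$-regular graphs on which $T$ has norm at most $\lambda$ on the mean-zero functions in $\ell_{2}$. We fix such a sequence of graphs, and prove \eqref{eq:poincare} for it. We may assume that $\bar{h}=0$, and we write
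$$a=\avg_{v}\|h_{v}\|,\qquad b=\avg_{u\sim v}\|h_{u}-h_{v}\|.$$
The real dual of a complex space is isometric to its complex dual, so we may work with the latter.

\subsubsection{The case of $C^{*}$-algebras}

\begin{proposition}[cf. \cite{Mat,Oza}]\label{prop:cstar}
The predual of any von Neumann algebra $\mathcal{N}$ satisfies \eqref{eq:poincare} on these graphs.
\end{proposition}

\begin{proof}
Consider the Mazur map $\xi:L_{1}(\mathcal{N})\to L_{2}(\mathcal{N})$, which sends an element with polar decomposition $\phi=u|\phi|$ to $u|\phi|^{1/2}$. Ricard \cite{Ric} proved that $\xi$ is $\frac12$-H\"older on balls, and that its inverse is Lipschitz on balls. By homogeneity, there is a constant $c$ with
\begin{align*}
\|\xi(\phi)-\xi(\psi)\|_{2}&\le c\|\phi-\psi\|^{1/2},\\
\|\phi-\psi\|&\le c\|\xi(\phi)-\xi(\psi)\|_{2}\big(\|\phi\|^{1/2}+\|\psi\|^{1/2}\big).
\end{align*}
Since $L_{2}(\mathcal{N})$ is a Hilbert space, the spectral gap gives
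$$\avg_{u,v}\|\xi(h_{u})-\xi(h_{v})\|_{2}^{2}\le\frac{1}{1-\lambda}\avg_{u\sim v}\|\xi(h_{u})-\xi(h_{v})\|_{2}^{2}\le2c^{2}b.$$
By Cauchy-Schwarz, $a\le\avg_{u,v}\|h_{u}-h_{v}\|\le c(2c^{2}b)^{1/2}(4a)^{1/2}$. Thus $a\le8c^{4}b$.
\end{proof}

\subsubsection{The case of analytic functions}
We give the circle its normalised measure. The dual of $L_{1}/H^{1}_{0}$ is $H^{\infty}$, under the pairing $\int Fx$.

\begin{proposition}\label{prop:hardy}
The space $L_{1}/H^{1}_{0}$ satisfies \eqref{eq:poincare} on these graphs, with $C=14$.
\end{proposition}

\begin{proof}
Choose $z_{v}\in B_{H^{\infty}}$ with $h_{v}(z_{v})=\|h_{v}\|$, and put $x=T(z-\avg_{v}z_{v})$. Then $\|x_{v}\|_{\infty}\le2$, and $\avg_{v}|x_{v}|^{2}\le\lambda^{2}$ almost everywhere on the circle. Since $T$ is symmetric and $\bar{h}=0$,
\begin{equation}\label{eq:hardyone}
\Big|\avg_{v}h_{v}(x_{v})\Big|=\Big|\avg_{v}(Th)_{v}(z_{v})\Big|\ge a-b.
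\end{equation}

Represent $h_{v}$ by $F_{v}\in L_{1}$ with $\|F_{v}\|_{1}\le2\|h_{v}\|$, and fix $\eta>0$. Let $\mathcal{H}$ denote harmonic conjugation, which is a contraction of $L_{2}$. Following the iteration of Rubio de Francia, put
$$g_{0}=|F_{v}|^{1/2}+\eta,\qquad g_{j+1}=|\mathcal{H}g_{j}|,\qquad w_{v}=\sum_{j\ge0}2^{-j}g_{j}.$$
Then $w_{v}\ge g_{0}$, $\|w_{v}\|_{2}\le2(\|F_{v}\|_{1}^{1/2}+\eta)$, and $|\mathcal{H}w_{v}|\le2w_{v}$. Hence $W_{v}=w_{v}+\mathrm{i}\mathcal{H}w_{v}$ lies in $H^{2}$, has real part at least $\eta$ in the disc, and satisfies $|W_{v}|\le3w_{v}$ on the circle. The functions $s_{uv}=W_{u}/(W_{u}+W_{v})$ therefore lie in $H^{2}$, and
$$s_{uv}+s_{vu}=1,\qquad|s_{uv}|\le\frac{3w_{u}}{w_{u}+w_{v}}.$$
In particular, they lie in $H^{\infty}$. From the identity
$$h_{v}(x_{v})=h_{v}(s_{uv}x_{v})+h_{u}(s_{vu}x_{v})+(h_{v}-h_{u})(s_{vu}x_{v})$$
and the bound $|F_{v}|\le w_{v}^{2}$, we obtain
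\begin{equation}\label{eq:hardytwo}
|h_{v}(x_{v})|\le3\int|x_{v}|w_{v}w_{u}+6\|h_{u}-h_{v}\|.
\end{equation}

At almost every point of the circle, split the function $v\mapsto w_{v}$ into its mean and its mean-zero part. This gives
\begin{align*}
\avg_{u\sim v}|x_{v}|w_{v}w_{u}&\le\Big(\avg_{v}|x_{v}|w_{v}\Big)\Big(\avg_{v}w_{v}\Big)+\lambda\Big(\avg_{v}|x_{v}|^{2}w_{v}^{2}\Big)^{1/2}\Big(\avg_{v}w_{v}^{2}\Big)^{1/2}\\
&\le3\lambda\avg_{v}w_{v}^{2}.
\end{align*}
Now average \eqref{eq:hardytwo} over adjacent pairs, and let $\eta\to0$. The upper limit of $\int\avg_{v}w_{v}^{2}$ is at most $8a$. By \eqref{eq:hardyone}, we conclude that $a-b\le72\lambda a+6b$. That is, $a\le14b$.
\end{proof}

\begin{theorem}\label{thm:positive}
Every Banach space quotient of a $C^{*}$-algebra, of the disc algebra, or of $H^{\infty}$ is a K-space.
\end{theorem}

\begin{proof}
The dual of a $C^{*}$-algebra is the predual of a von Neumann algebra. The dual of $H^{\infty}$ is the bidual of $L_{1}/H^{1}_{0}$. By the F.~and M.~Riesz Theorem, the dual of the disc algebra is the $\ell_{1}$-sum of $L_{1}/H^{1}_{0}$ and the space of singular measures, which is a subspace of $C(\mathbb{T})^{*}$. Propositions \ref{prop:cstar} and \ref{prop:hardy} show that all these duals admit expanders. Now apply Corollary \ref{cor:expanders}.
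\end{proof}

\subsection{Counterexamples to the conjecture}
Let $r\ge1$ be an integer, and put $N_{r}=2\cdot4^{r}$. On a subcubic $N_{r}$-labelled graph, define
$$\pi_{i}(v)=\max\{0,1-\dist(v,V_{i})/r\},\qquad\zeta_{i}=\pi_{i}-\avg_{j}\pi_{j}.$$
At each vertex, at most $4^{r}$ of the functions $\pi_{j}$ are non-zero. Therefore
\begin{equation}\label{eq:bumps}
\sum_{i}\zeta_{i}=0,\qquad\zeta_{i}\ge\tfrac12\text{ on }V_{i},\qquad|\zeta_{i}(u)-\zeta_{i}(v)|\le2\min\{1,\dist(u,v)/r\}.
\end{equation}

\subsubsection{Cotype two and biduals}
Let $M_{1},M_{2},\ldots$ be a list of the finite connected subcubic graphs, in which each occurs infinitely often. Let $M$ be their disjoint union, and put
$$X=\Big(\bigoplus_{n}\Lambda(M_{n})\Big)_{c_{0}}.$$
The summands are finite-dimensional, so $X$ is separable and $X^{**}=\Lambda(M)$.

\begin{theorem}\label{thm:main}
The space $X$ is a K-space. Its bidual is not a K-space, although $X^{***}$ has cotype $2$. Moreover, $X^{**}$ has a separable subspace that is not a K-space and whose dual has cotype $2$.
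\end{theorem}

\begin{proof}
Let $f$ be quasi-linear on $X$ with $Q(f)\le1$, and let $x_{1},\ldots,x_{N}$ be a null family. Let $\Pi_{n}$ be the projection onto the first $n$ summands, whose range is $\Lambda(M_{1}\sqcup\cdots\sqcup M_{n})$. Both $(\Pi_{n}x_{i})_{i}$ and $(x_{i}-\Pi_{n}x_{i})_{i}$ are null families. Apply Theorem \ref{thm:finite} to the first and \eqref{eq:sum} to the second. We get
$$\Big|\avg_{i}f(x_{i})\Big|\le2+\kappa_{0}+\sum_{i}\|x_{i}-\Pi_{n}x_{i}\|.$$
Letting $n\to\infty$ shows that $\kappa(X)\le\kappa_{0}+2$, so $X$ is a K-space.

The space $X^{***}=\Lambda(M)^{*}$ has cotype $2$ by Theorem \ref{thm:cotypetwo}.

Next, fix $r$. There are countably many subcubic $N_{r}$-labelled graphs up to isomorphism. Identify them with distinct components of $M$. Define $x_{i}$ to be $\frac12\omega(r)\zeta_{i}$ on each of these components, and zero on the others. By concavity, $\omega(r)\min\{1,t/r\}\le\omega(t)$. So \eqref{eq:bumps} shows that $\mathbf{x}^{r}=(x_{i})_{i}$ is a null family in $\Lambda(M)$.

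Let $\Gamma$ be any subcubic $N_{r}$-labelled graph, regarded as a component of $M$, and fix a vertex $o$ of $\Gamma$. The map $h_{v}=\delta_{v}-\delta_{o}$ is $1$-Lipschitz. Since $\sum_{i}x_{i}(o)=0$ and the $V_{i}$ have equal size,
$$\cost(\mathbf{x}^{r},\Gamma)\ge\frac{1}{mN_{r}}\sum_{i}\sum_{v\in V_{i}}x_{i}(v)\ge\frac{\omega(r)}{4}.$$
Hence $\gamma_{3}(X^{**})=\infty$, and $X^{**}$ is not a K-space by Theorem \ref{thm:criterion}.

For the last claim, we build countable rational subspaces $D_{0}\subset D_{1}\subset\cdots$ of $\Lambda(M)$. Let $D_{0}$ contain all the families $\mathbf{x}^{r}$. For each finite family in $D_{n}\cap B_{\Lambda(M)}$ and each rational $a$ with $|a|\le1$, let $D_{n+1}$ contain elements $g_{\eps}$ as in Theorem \ref{thm:cotypetwo}. Let $Y$ be the closure of $\bigcup_{n}D_{n}$. The set $\bigcup_{n}D_{n}\cap B_{\Lambda(M)}$ is dense in $B_{Y}$, so \eqref{eq:lift} shows that $Y^{*}$ has cotype $2$. Restricting the functionals $h_{v}$ to $Y$ shows that $\gamma_{3}(Y)=\infty$.
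\end{proof}

\begin{remark}
The contrast between $X$ and $X^{**}$ comes from the size of the auxiliary graph. In Theorem \ref{thm:finite}, the graph $G$ is chosen after the finite graph on which the functions live, and may be much larger. A null family in $X^{**}$ can be adapted to all finite graphs at once.
\end{remark}

\subsubsection{Reflexive examples}

\begin{theorem}\label{thm:reflexive}
For each $q>2$, there is a separable reflexive Banach space that is not a K-space and whose dual has cotype $q$.
\end{theorem}

\begin{proof}
Choose $0<\alpha<1-2/q$. Give the finite set $K_{r}=\{0,\frac1r,\ldots,1\}^{N_{r}}$ the supremum metric, and put
$$Y=\Big(\bigoplus_{r\ge1}\Lip_{\alpha}(K_{r})\Big)_{\ell_{2}}.$$
This space is separable and reflexive. By Theorem \ref{thm:holder}, its dual is an $\ell_{2}$-sum of spaces of cotype $q$ with a common constant, and so has cotype $q$.

Since $K_{r}$ has diameter $1$, the functions $x_{i}(u)=\frac12(u_{i}-\avg_{j}u_{j})$ form a null family $\mathbf{x}$ in the $r$th summand. For any subcubic $N_{r}$-labelled graph $\Gamma$, the map $\pi=(\pi_{i})_{i}:\Gamma\to K_{r}$ is $\frac1r$-Lipschitz. Hence $h_{v}=r^{\alpha}(\delta_{\pi(v)}-\delta_{0})$ is a $1$-Lipschitz map to $Y^{*}$. As $x_{i}(\pi(v))=\frac12\zeta_{i}(v)$, we get $\cost(\mathbf{x},\Gamma)\ge r^{\alpha}/4$ from \eqref{eq:bumps}. Thus $\gamma_{3}(Y)=\infty$.
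\end{proof}

\subsection{Coarse embeddings}
Finally, we record the metric consequences announced in the introduction.

\begin{corollary}\label{cor:coarse}\leavevmode
\begin{enumerate}
\item Let $q>2$ and $0<\alpha<1-2/q$. Every metric space admits a map $\iota$ to a Banach space of cotype $q$ with $\|\iota(u)-\iota(v)\|=\dist(u,v)^{\alpha}$. In particular, $c_{0}$ embeds both coarsely and uniformly in such a space.
\item Every connected graph of bounded degree admits a map $\iota$ to a Banach space of cotype $2$ with $\|\iota(u)-\iota(v)\|=\log_{2}(1+\dist(u,v))$.
\item There is a Banach space of cotype $2$ that does not admit expanders.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1) and (2), fix a point $o$, put $\iota(u)=\delta_{u}-\delta_{o}$, and apply Theorems \ref{thm:holder} and \ref{thm:cotypetwo}. For (3), take the space $X^{***}$ of Theorem \ref{thm:main}. If it admitted expanders, then $X^{**}$ would be a K-space by Corollary \ref{cor:expanders}.
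\end{proof}

\begin{thebibliography}{CSC23}

\bibitem[Bou84]{Bou} J.~Bourgain, \textit{New Banach space properties of the disc algebra and $H^{\infty}$}, Acta Math. \textbf{152} (1984), 1--48.

\bibitem[CSC23]{CC} F.~Cabello S\'anchez and J.~M.~F. Castillo, \textit{Homological methods in Banach space theory}, Cambridge University Press, 2023.

\bibitem[ES63]{ES} P.~Erd\H{o}s and H.~Sachs, \textit{Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl}, Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe \textbf{12} (1963), 251--257.

\bibitem[Kal78]{Kal78} N.~J. Kalton, \textit{The three space problem for locally bounded $F$-spaces}, Compositio Math. \textbf{37} (1978), 243--276.

\bibitem[Kal03]{Kal03} N.~J. Kalton, \textit{Quasi-Banach spaces}, Handbook of the geometry of Banach spaces, Vol.~2, North-Holland, 2003, 1099--1130.

\bibitem[Kal04]{Kal04} N.~J. Kalton, \textit{Spaces of Lipschitz and H\"older functions and their applications}, Collect. Math. \textbf{55} (2004), 171--217.

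\bibitem[KR83]{KR} N.~J. Kalton and J.~W. Roberts, \textit{Uniformly exhaustive submeasures and nearly additive set functions}, Trans. Amer. Math. Soc. \textbf{278} (1983), 803--816.

\bibitem[Kel26]{Kelly} J.~Kelly, \textit{Proto-exact categories and injective Banach modules}, arXiv:2603.07840 (2026).

\bibitem[Kis99]{Kis} S.~V. Kislyakov, \textit{Interpolation of $H^{p}$-spaces: some recent developments}, Israel Math. Conf. Proc. \textbf{13} (1999), 102--140.

\bibitem[Laf09]{Laf} V.~Lafforgue, \textit{Propri\'et\'e (T) renforc\'ee banachique et transformation de Fourier rapide}, J. Topol. Anal. \textbf{1} (2009), 191--206.

\bibitem[LPS88]{LPS} A.~Lubotzky, R.~Phillips, and P.~Sarnak, \textit{Ramanujan graphs}, Combinatorica \textbf{8} (1988), 261--277.

\bibitem[Mat97]{Mat} J.~Matou\v{s}ek, \textit{On embedding expanders into $\ell_{p}$ spaces}, Israel J. Math. \textbf{102} (1997), 189--197.

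\bibitem[MN08]{MN08} M.~Mendel and A.~Naor, \textit{Metric cotype}, Ann. of Math. (2) \textbf{168} (2008), 247--298.

\bibitem[MN14]{MN14} M.~Mendel and A.~Naor, \textit{Nonlinear spectral calculus and super-expanders}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{119} (2014), 1--95.

\bibitem[Oza04]{Oza} N.~Ozawa, \textit{A note on non-amenability of $\mathcal{B}(\ell_{p})$ for $p=1,2$}, Internat. J. Math. \textbf{15} (2004), 557--565.

\bibitem[Rib79]{Ribe} M.~Ribe, \textit{Examples for the nonlocally convex three space problem}, Proc. Amer. Math. Soc. \textbf{73} (1979), 351--355.

\bibitem[Ric15]{Ric} \'E.~Ricard, \textit{H\"older estimates for the noncommutative Mazur maps}, Arch. Math. (Basel) \textbf{104} (2015), 37--45.

\bibitem[Sch26]{Scholze} P.~Scholze, \textit{Lectures on analytic geometry}, arXiv:2605.03655 (2026).

\end{thebibliography}
\end{document}
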